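# Finite-key security of squeezed-state quantum key distribution at the Gaussian rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that key distribution with Gaussian-modulated squeezed states and homodyne detection is composably secure against general attacks at finite block length. The key length is given in closed form and converges to the rate allowed by Gaussian attacks. On a pure-loss channel, any nonzero squeezing yields key at any loss, and strong squeezing approaches the secret-key capacity. The proof also covers coherent states with homodyne detection. It needs no symmetrization, photon-number cutoff, auxiliary energy test or numerical optimization.

## I. Introduction

Security proofs for continuous-variable key distribution draw on two ideas. One is verification: if a random sample of the signals is only slightly disturbed, so are the others, whatever the eavesdropper has done. The other is Gaussian extremality: the second moments of the quadratures limit how much she can know. The two are hard to combine for a finite block, because second moments are unbounded and those of $q$ do not commute with those of $p$.

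Gottesman and Preskill [1] applied the first idea, in the form given by Shor and Preskill [2], to squeezed states and homodyne detection. Their proof requires 2.51 dB of squeezing. For the channel they analyze, it tolerates 0.367 attenuation lengths, or 1.6 dB of loss.

The second idea [3,4] gives far better rates for Gaussian modulation of squeezed [5] or coherent [6] states, and allows arbitrary loss when the key is taken from Bob's data [6,7]. These rates are asymptotic. Their extension to general attacks by de Finetti arguments [8] requires energy tests and extremely long blocks.

Three lines of work treat realistic blocks.

- Entropic uncertainty relations apply to squeezed states and homodyne detection [9], and reach about 16 km with 11 dB of squeezing. Even with unlimited squeezing and block length, they give no key at transmittance below $1-2/e$, a loss of 5.8 dB [10].
- Leverrier's Gaussian de Finetti method [11], recently freed of active symmetrization [12], attains the Gaussian rate for coherent states and heterodyne detection. It relies on a unitary symmetry that homodyne data lack.
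- Finite constellations of coherent states have been treated by phase-error estimation [13] and, with heterodyne detection, by entropy accumulation and numerical optimization [14].

To our knowledge, no explicit finite-key bound against general attacks reaches the Gaussian rate for a homodyne protocol. We prove one here. It removes the loss ceiling of [1,9] and the squeezing threshold of [1]. With strong squeezing it approaches the capacity $-\log_2(1-\eta)$ of a pure-loss channel of transmittance $\eta$ [15]. At high loss this is twice the asymptotic rate of the heterodyne protocol.

The idea is to write Gaussian extremality as a bound by one observable $\hat\chi$, and then replace $\hat\chi$ by the bounded operator $\hat\chi/(1+t\hat\chi)$. This operator plays the part of the phase-error rate. We show that it controls the secrecy of the key, and that separate measurements of $q$ and $p$ control it in turn.

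In §II we construct $\hat\chi$, and in §III we derive the privacy and verification bounds. The protocol and its security theorem are in §IV. Rates on Gaussian channels are found in §V, losses and imperfections are discussed in §VI, and §VII concludes.

## II. An observable that bounds Eve's information

We set $[q,p]=i$ and use natural logarithms. We write $D(\rho\|\tau)=\mathrm{tr}\,\rho(\ln\rho-\ln\tau)$, also for unnormalized operators. In each round Alice holds a mode $A$ and Bob a mode $B$.

Before the protocol they choose a centered Gaussian reference state $\sigma$, normally the state they expect to share. Security will not depend on this guess being correct. The state has no $q$–$p$ correlations, and

$$\langle q_A^2\rangle=\langle p_A^2\rangle=a,\quad \langle q_B^2\rangle=\langle p_B^2\rangle=b,\quad \langle q_Aq_B\rangle=-\langle p_Ap_B\rangle=c .$$

Define $a'=a-c^2/b$, $\tanh2\zeta=2c/(a+b)$, and

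$$\nu_{1,2}=\tfrac12\left[\sqrt{(a+b)^2-4c^2}\pm(a-b)\right],\qquad \nu_3=\sqrt{aa'} .\tag{1}$$

Here $\nu_1,\nu_2$ are the symplectic eigenvalues of $\sigma$, and $\nu_3$ is that of Alice's state $\sigma_y$ given $q_B=y$. We require $\nu_1,\nu_2>\frac12$, so that $\sigma$ and $\sigma_y$ have full rank. Let

$$g(\nu)=(\nu+\tfrac12)\ln(\nu+\tfrac12)-(\nu-\tfrac12)\ln(\nu-\tfrac12),\qquad \omega_j=g'(\nu_j).$$

Eve's Holevo information about $q_B$ in the state $\sigma$ is

$$\chi_\sigma=g(\nu_1)+g(\nu_2)-g(\nu_3).\tag{2}$$

Test data will be scored with the quadratic forms

$$\begin{aligned}
Q(x,y)&=\tfrac{\omega_1}2(x\cosh\zeta-y\sinh\zeta)^2+\tfrac{\omega_2}2(y\cosh\zeta-x\sinh\zeta)^2-\tfrac{\omega_3\nu_3}{2a'}(x-cy/b)^2,\\
P(x,y)&=\tfrac{\omega_1}2(x\cosh\zeta+y\sinh\zeta)^2+\tfrac{\omega_2}2(y\cosh\zeta+x\sinh\zeta)^2-\tfrac{\omega_3\nu_3}{2a}x^2,
\end{aligned}\tag{3}$$

whose symmetric matrices we call $\mathsf Q$ and $\mathsf P$.

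Alice's record $x$ is her quadrature plus independent Gaussian noise of variance $v$. Homodyne detection has $v=0$, and heterodyne detection has $v=\frac12$. The noise raises the mean scores by $\mu_q=v\mathsf Q_{11}$ and $\mu_p=v\mathsf P_{11}$, and we put $\mu=\max(\mu_q,\mu_p)$. Define

$$\begin{gathered}
\hat Q=Q(q_A,q_B)+\mu_q,\qquad \hat P=P(p_A,p_B)+\mu_p,\qquad \hat\chi=\hat Q+\hat P-h,\\
h=\omega_1\nu_1+\omega_2\nu_2-\omega_3\nu_3-\chi_\sigma+\mu_q+\mu_p .
\end{gathered}\tag{4}$$

Then $\mathrm{tr}\,\sigma\hat\chi=\chi_\sigma$. Real quadratic polynomials in the quadratures are essentially self-adjoint on Schwartz space, and we always mean their closures.

To form a raw key symbol $Z$, Bob divides the $q_B$ axis into $d\ge2$ intervals. These are equally probable under the reference density $r$, a centered Gaussian of variance $b$. Let $\{M_z\}$ be this measurement.

Consider a vector $\phi$ on $ABRE$, where Eve holds $E$ and $R$ is everything else. We take $E$ finite dimensional until §IV. Let $\phi_E$ be Eve's marginal, $\phi_{ZE}$ the joint operator after Bob's measurement, and $u=\mathbb 1_Z/d$. The deviation of $Z$ from a uniform secret symbol is

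$$F(\phi)=D(\phi_{ZE}\|u\otimes\phi_E)\ge0 .$$

We claim that, for every $\phi$ in the domain of $\hat\chi$,

$$F(\phi)\le\langle\phi|\hat\chi|\phi\rangle .\tag{5}$$

This is the extremality argument of [4] with the Gaussian state held fixed. An affine bound of the same kind is used for heterodyne data in [12].

To derive eq. (5), note that $F$ is continuous and that both sides scale as $\|\phi\|^2$. So we may take $\phi$ to be a unit vector that is a finite sum of products with Schwartz factors on $AB$. Its marginal $\rho$ on $AB$ then has finite rank and finite energy. Let $r_\rho$ be the density of $q_B$ and $\rho_y$ Alice's conditional state.

Giving Eve $R$ and undoing the binning can only increase the relative entropy. Since the state of $ARE$ given $y$ is pure,

$$F(\phi)\le D(r_\rho\|r)+S(\rho)-\int dy\,r_\rho(y)S(\rho_y).$$

Monotonicity of relative entropy under the measurement of $q_B$ gives

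$$D(\rho\|\sigma)\ge D(r_\rho\|r)+\int dy\,r_\rho(y)D(\rho_y\|\sigma_y).$$

Combining the two,

$$F(\phi)\le-\mathrm{tr}\,\rho\ln\sigma+\int dy\,r_\rho(y)\,\mathrm{tr}\,\rho_y\ln\sigma_y .\tag{6}$$

A thermal mode of variance $\nu$ has $-\ln\sigma=g(\nu)+g'(\nu)[\frac12(q^2+p^2)-\nu]$. The normal modes of $\sigma$ and of $\sigma_y$ are the combinations squared in eq. (3). Hence the right side of eq. (6) is $\mathrm{tr}\,\rho\hat\chi$, which proves eq. (5).

In particular $\hat\chi\ge0$. Applying this to far-displaced states shows that $\mathsf Q,\mathsf P\ge0$. We will also need the constant

$$\kappa=\tfrac32\,\mathrm{tr}(\mathsf Q\mathsf P)\le\tfrac38(\omega_1^2+\omega_2^2),\tag{7}$$

where the bound follows by dropping the negative terms in eq. (3).

## III. Privacy and verification

### A. Two estimates for the relative entropy

Put $\lambda=\ln(d+1)$. Let $\rho,\tau$ be positive matrices of trace at most one with $\rho\le d\,\tau$, and let $0<s\le1/\lambda$. Then

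$$\mathrm{tr}\,\rho(\ln\rho-\ln\tau)^2\le\lambda^2,\tag{8}$$

$$\mathrm{tr}\,\rho^{1+s}\tau^{-s}\le\mathrm{tr}\,\rho+sD(\rho\|\tau)+2s^2\lambda^2 .\tag{9}$$

These are variants of standard estimates [16]. To prove them, let $\rho_i,e_i$ and $\tau_j,e'_j$ be the nonzero eigenvalues and their eigenvectors. Let the random variable $L$ equal $\ln(\rho_i/\tau_j)$ with probability $\rho_i|\langle e_i|e'_j\rangle|^2$, and zero with the remaining probability $1-\mathrm{tr}\,\rho$.

Since $\mathrm{tr}\,\rho^2\tau^{-1}\le d\,\mathrm{tr}\,\rho$, we have

$$2\,\mathbb E\cosh L\le d\,\mathrm{tr}\,\rho+1+2(1-\mathrm{tr}\,\rho)\le d+1\le2\cosh\lambda .$$

Both $L^2$ and $\cosh sL$ are increasing concave functions of $\cosh L$, because the slopes $2L/\sinh L$ and $s\sinh(sL)/\sinh L$ decrease for $L>0$. Jensen's inequality gives $\mathbb EL^2\le\lambda^2$, which is eq. (8). It also gives

$$\mathbb E(e^{sL}-1-sL)\le2\,\mathbb E(\cosh sL-1)\le2(\cosh s\lambda-1)\le2s^2\lambda^2,$$

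which is eq. (9).

Eq. (8) makes $F$ Lipschitz on the unit ball, by an argument like that of [17]:

$$|F(\psi)-F(\phi)|\le2\lambda\|\psi-\phi\| .\tag{10}$$

Let $\varphi$ move along the segment from $\phi$ to $\psi$. By continuity we may assume $\varphi_{ZE}>0$ throughout. (Enlarge $R$, rescale slightly, and add to both endpoints the same small orthogonal component with a full-rank $ZE$ marginal.) Write $\ln\varphi_{ZE}-\ln(u\otimes\varphi_E)=\bigoplus_zL_z$. Then

$$\dot F=2\,\mathrm{Re}\sum_z\langle\dot\varphi|M_z\otimes L_z|\varphi\rangle,\qquad
|\dot F|\le2\|\dot\varphi\|\Big(\sum_z\langle\varphi|M_z\otimes L_z^2|\varphi\rangle\Big)^{1/2}.$$

Because $\varphi_{ZE}\le d\,u\otimes\varphi_E$, eq. (8) bounds the last sum by $\lambda^2$. Integrating proves eq. (10).

### B. A bounded phase-error operator

For $t>0$ and $0<s\le1/\lambda$, define $\alpha=1+s$, $\delta=\lambda^2(t+3s)$, and

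$$f_t(x)=\frac{x}{1+tx},\qquad G=1+sf_t(\hat\chi).\tag{11}$$

The operator $G$ is bounded, and with $t'=s+t$ its inverse is

$$G^{-1}=\frac{1+t\hat\chi}{1+t'\hat\chi}=1-sf_{t'}(\hat\chi).$$

Let $\Gamma(\rho\|\tau)=\mathrm{tr}\,(\tau^{-s/2\alpha}\rho\,\tau^{-s/2\alpha})^\alpha$, with inverses taken on the support. We claim that every unit vector $\psi$ satisfies

$$\Gamma(\psi'_{ZE}\|u\otimes\psi_E)\le e^{s\delta},\qquad \psi'=G^{-1/2}\psi .\tag{12}$$

No energy constraint is placed on $\psi$.

Since $G\ge1$, we have $\psi'_E\le\psi_E$. It follows that $\psi'_{ZE}\le d\,u\otimes\psi_E$, and that $D(\psi'_{ZE}\|u\otimes\psi_E)\le F(\psi')$. The Araki–Lieb–Thirring inequality gives $\Gamma(\rho\|\tau)\le\mathrm{tr}\,\rho^{1+s}\tau^{-s}$. So by eq. (9),

$$\Gamma(\psi'_{ZE}\|u\otimes\psi_E)\le1-s\langle\psi|f_{t'}(\hat\chi)|\psi\rangle+sF(\psi')+2s^2\lambda^2 .\tag{13}$$

We cannot apply eq. (5) to $\psi'$, which may have infinite energy. We apply it instead to $\phi=(1+t'\hat\chi)^{-1}\psi$. The commuting operators involved obey $(1+t'\hat\chi)^{-1}\le G^{-1/2}\le1$, so $\|\psi'-\phi\|\le\|\psi-\phi\|$. Eqs. (5) and (10) then give

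$$\begin{aligned}
F(\psi')&\le\langle\phi|\hat\chi|\phi\rangle+2\lambda\|\psi-\phi\|\\
&\le\langle\phi|\hat\chi|\phi\rangle+\|\psi-\phi\|^2/t'+t'\lambda^2\\
&=\langle\psi|f_{t'}(\hat\chi)|\psi\rangle+t'\lambda^2 .
\end{aligned}$$

The last step is the identity $(x+t'x^2)/(1+t'x)^2=f_{t'}(x)$. In eq. (13) the terms containing $f_{t'}$ now cancel. What remains is $1+s\delta$, which proves eq. (12).

### C. Privacy amplification

To pass to many rounds we chain Rényi quantities, as in [18]. For any vector $\varphi$ on $ABRE$, eq. (12) implies

$$\sum_z\mathrm{tr}\big[(M_z^{1/2}G^{-1/2}\varphi)_E\big]^\alpha\le d^{-s}e^{s\delta}\,\mathrm{tr}\,\varphi_E^\alpha .\tag{14}$$

To see this, normalize so that $\mathrm{tr}\,\varphi_E^\alpha=1$ and take $\psi=\varphi_E^{s/2}\varphi$. Because $R$ is arbitrary, eq. (14) can be applied to one round after another, with all other rounds included in $R$.

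Let $\rho$ be an unnormalized state of $k$ rounds and $E$, with purification $\Psi$. Set

$$m=\mathrm{tr}\,\rho\,G^{\otimes k},\qquad \Phi=m^{-1/2}(G^{1/2})^{\otimes k}\Psi,\qquad \tau=\Phi_E .$$

Then $\tau$ is a normalized state, and $\varphi=\tau^{-s/2\alpha}\Phi$ has $\mathrm{tr}\,\varphi_E^\alpha=1$. Applying eq. (14) $k$ times to $\varphi$ gives

$$\Gamma(\rho_{Z^kE}\|\mathbb 1\otimes\tau)\le m^\alpha\,d^{-ks}e^{ks\delta}.\tag{15}$$

Suppose Bob publishes a function of $Z^k$ that takes at most $e^{\rm leak}$ values. Adjoining a uniform distribution on these values to $\tau$ multiplies $\Gamma$ by at most $e^{s\cdot{\rm leak}}$. Restricting to the event that Alice accepts replaces the state by a smaller operator, and so cannot increase $\Gamma$.

We now use Dupuis's hashing theorem [19]. Let a classical register $W$ be mapped to an $\ell$-bit key $K$ by a random strongly two-universal hash function. For $1<\alpha\le2$ and any state $\tau$ whose support contains that of $\rho_E$,

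$$\tfrac12\,\mathbb E\,\|\rho_{KE}-2^{-\ell}\mathbb 1_K\otimes\rho_E\|_1\le\big[2^{s\ell}\,\Gamma(\rho_{WE}\|\mathbb 1\otimes\tau)\big]^{1/\alpha}.$$

Both sides are homogeneous of degree one in $\rho$, so normalization is not needed. With eq. (15), the distance $\Delta$ of Bob's accepted key from an ideal key satisfies

$$\Delta\le\exp\Big\{\frac s{1+s}\big[\ell\ln2+{\rm leak}-k(\ln d-\delta)\big]\Big\}\ \mathrm{tr}\,\rho\,G^{\otimes k}.\tag{16}$$

### D. Verification

Alice and Bob cannot measure $G$. In any one round they can test only $q$ or only $p$. The link between these tests and $G$ is the inequality

$$\hat Q\hat P+\hat P\hat Q\ge-\kappa\tag{17}$$

on Schwartz space.

To prove it, we may drop the nonnegative shifts $\mu_q,\mu_p$ and assume by continuity that $\mathsf Q>0$. A linear change of coordinates, with the dual change of momenta, brings the forms to $\sum_jq_j^2$ and $\sum_j\beta_jp_j^2$. Here $\beta_j\ge0$ and $\sum_j\beta_j=\mathrm{tr}(\mathsf{QP})$. Terms involving different modes are nonnegative, and for a single mode

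$$q^2p^2+p^2q^2=\tfrac12(qp+pq)^2-\tfrac32 .$$

This proves eq. (17). From it we deduce, for any $t_0>0$,

$$\frac1{1+t_0\hat Q}+\frac1{1+t_0\hat P}\le1+\frac1{1+t_0(\hat Q+\hat P)}+\kappa t_0^2 .\tag{18}$$

This is a quantitative form of the observation of Moslehian and Najafi [20] that a positive anticommutator makes operator monotone functions subadditive.

Write $H_1=t_0\hat Q$, $H_2=t_0\hat P$ and $N=1+H_1+H_2$. By essential self-adjointness, vectors $\psi=N\phi$ with $\phi$ Schwartz are dense. For such a vector,

$$\begin{aligned}
\langle\psi|(1+H_1)^{-1}|\psi\rangle&=\langle\phi|1+H_1+2H_2+H_2(1+H_1)^{-1}H_2|\phi\rangle\\
&\le\langle\phi|1+H_1+2H_2+H_2^2|\phi\rangle .
\end{aligned}$$

Adding the same bound with the indices exchanged gives, on the right,

$$\langle\phi|N^2+N-H_1H_2-H_2H_1|\phi\rangle\le\|\psi\|^2+\langle\psi|N^{-1}|\psi\rangle+\kappa t_0^2\|\phi\|^2 .$$

Since $\|\phi\|\le\|\psi\|$, eq. (18) follows.

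Now suppose that a round is used for the key with probability $\gamma_K$, for a $q$ test with probability $\gamma$, and for a $p$ test with probability $\gamma$. Otherwise it is discarded. Choose $t>0$ with $(h+2\mu)t<1$, and set

$$t_0=\frac t{1-ht},\qquad t_1=\frac t{1-(h+2\mu)t},\qquad s=\frac{\gamma}{\gamma_K}\,t(1-ht).\tag{19}$$

Give a $q$ test with outcome $(x,y)$ the weight $e^{-t_1Q(x,y)}$. The mean weight is represented by the operator

$$T_q=\mathbb E_w\,e^{-t_1Q(q_A+w,\,q_B)},$$

where $w$ is the noise in Alice's record. Complete the square in $x$, do the Gaussian integral, and use $\ln(1+y)\ge y/(1+y)$. The result is

$$T_q\le\exp\Big(-\frac{t_1\hat Q}{1+2t_1\mu}\Big)=e^{-t_0\hat Q}\le\frac1{1+t_0\hat Q},$$

and likewise for $T_p$. Furthermore,

$$\big[1+t_0(\hat Q+\hat P)\big]^{-1}=(1-ht)\big[1-tf_t(\hat\chi)\big].$$

So eq. (18) gives

$$T_q+T_p\le2-ht+\kappa t_0^2-t(1-ht)f_t(\hat\chi).$$

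Our choice of $s$ makes the last term cancel against $G$:

$$O\equiv\gamma_KG+\gamma T_q+\gamma T_p+(1-\gamma_K-2\gamma)\le1-\gamma(ht-\kappa t_0^2).\tag{20}$$

This is an operator inequality and $O\ge0$. Therefore

$$\mathrm{tr}\,\rho\,O^{\otimes n}\le e^{-n\gamma(ht-\kappa t_0^2)}\tag{21}$$

for every state of $n$ rounds, however they are entangled.

## IV. A secure protocol with homodyne detection

Let Alice prepare a two-mode squeezed vacuum with quadrature variance $a=1/(2\tilde\Delta^2)$ and send one mode to Bob.

If she measures $q_A$ or $p_A$, this is exactly the Gaussian source of [1], which emits squeezed states of width $\tilde\Delta$. If she and Bob each choose $p$ with probability $\sqrt\gamma$, they can arrange $\gamma_K=1-2\sqrt\gamma$.

If she heterodynes, the source emits Gaussian-modulated coherent states [6]. If Bob then chooses $p$ with probability $\gamma$, they can arrange $\gamma_K=1-2\gamma$.

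In both cases she can prepare the signals directly, without entanglement.

**Homodyne key distribution**

**1:** Alice and Bob fix $\sigma$, $d$, $n$, $\gamma$, $\gamma_K$, $t$ and the security parameters $\epsilon,\epsilon_{\rm cor}$.

**2:** Alice sends $n$ signals. Bob measures $q$ or $p$ on each.

**3:** After all signals have arrived, they announce their bases. Rounds with matching basis $p$ are $p$ tests. Each round with matching basis $q$ is independently made a $q$ test or a key round, so that the overall probabilities are $\gamma$ and $\gamma_K$. Let $k$ be the number of key rounds.

**4:** They publish their digitized test values. Each test is scored with the supremum of $Q$, or of $P$, over its digitization cell. With $\Sigma$ the total score, they compute $\chi_{\rm obs}=\Sigma/(n\gamma)-h$. If $\Sigma$ is infinite, they abort.

**5:** Bob forms $Z^k$. He sends a syndrome and a two-universal tag of $\lceil\log_2(1/\epsilon_{\rm cor})\rceil$ bits, whose combined size is "leak" nats. This size may depend on the data announced in steps 3 and 4. Alice decodes, and aborts if the tag does not match.

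**6:** They apply a strongly two-universal hash with output length

$$\ell=\left\lfloor\frac{k\,[\ln d-\lambda^2(t+3s)]-{\rm leak}-n\gamma_K\chi^*}{\ln2}\right\rfloor,\tag{22}$$

aborting if $\ell\le0$. Here

$$\chi^*=\frac{1+s}{1-ht}\left[\frac{\chi_{\rm obs}+h}{1-(h+2\mu)t}-h+\frac{\kappa t}{(1-ht)^2}+\frac{\ln(1/\epsilon)}{n\gamma t}\right].\tag{23}$$

Let $\rho^{(\ell)}_{KE'}$ be the unnormalized output for key length $\ell$, where $K$ is Bob's key and $E'$ consists of Eve's system and the whole transcript. The protocol is $\epsilon$-secret if

$$\sum_{\ell\ge1}\tfrac12\big\|\rho^{(\ell)}_{KE'}-2^{-\ell}\mathbb 1_K\otimes\rho^{(\ell)}_{E'}\big\|_1\le\epsilon .\tag{24}$$

It is $\epsilon_{\rm cor}$-correct if it outputs unequal keys with probability at most $\epsilon_{\rm cor}$. Together these conditions give composable security with parameter $\epsilon+\epsilon_{\rm cor}$ [21].

**Theorem.** *Let $t>0$ satisfy $(h+2\mu)t<1$, and let $s$ in eq. (19) satisfy $s\le1/\lambda$. For every $n$ and every joint state of the $2n$ modes and Eve, the protocol is $\epsilon$-secret and $\epsilon_{\rm cor}$-correct.*

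Correctness follows from the collision probability of the tag.

For secrecy, project Eve's system onto increasing finite-dimensional subspaces and renormalize. The resulting states converge in trace norm, and the left side of eq. (24) is continuous in the state. Since the theorem assumes nothing about the state, it suffices to treat finite-dimensional $E$.

Let $o$ denote the announcements in steps 3 and 4. Let $\rho^o$ be the corresponding unnormalized state of the key rounds and $E$, with the probability of $o$ included. The numbers $k$, leak and $\ell$ are functions of $o$. By eqs. (19), (22) and (23), the exponent in eq. (16) is at most

$$-\frac{s}{1+s}\,n\gamma_K\chi^*=-t_1\Sigma+n\gamma(ht-\kappa t_0^2)+\ln\epsilon .$$

So the left side of eq. (24) is at most

$$\epsilon\,e^{n\gamma(ht-\kappa t_0^2)}\sum_oe^{-t_1\Sigma(o)}\,\mathrm{tr}\,\rho^o\,G^{\otimes k}.$$

Replacing the digitized scores by the exact ones can only increase the sum. The round types are independent of each other and of the state, so the sum is then $\mathrm{tr}\,\rho\,O^{\otimes n}$. Eq. (21) bounds the whole expression by $\epsilon$. ∎

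## V. Gaussian channels

Suppose the actual channel has transmittance $\eta$ and input-referred excess noise $\xi>0$, in shot-noise units. We take the resulting state as our reference, so that

$$b=\eta a+\tfrac12(1-\eta+\eta\xi),\qquad c^2=\eta(a^2-\tfrac14).$$

The mutual information between Alice's record $X$ and Bob's outcome $Y$ is

$$I=-\tfrac12\ln(1-\varrho^2),\qquad \varrho^2=\frac{c^2}{b(a+v)} .$$

The Gaussian rate is the Devetak–Winter rate $I-\chi_\sigma$ [3,4,22]. In this section we take the digitization of the tests to be negligibly fine.

Binning the key costs little:

$$I(X;Z)\ge-\tfrac12\ln\big[1-\varrho^2(1-4/d)\big].\tag{25}$$

To see this, scale $X$ and $Y$ to unit variance. In each outer interval, $Y$ has conditional variance at most one. The normal density is at least $\sqrt{2/\pi}$ times the smaller tail probability. Hence the $(j+1)$th interval from the nearer end has width at most $\sqrt{\pi/2}/j$, and

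$$\mathbb E\,\mathrm{Var}(Y|Z)\le\frac2d\Big(1+\frac\pi8\sum_{j\geq1}j^{-2}\Big)<\frac4d .$$

So $X$ can be estimated from $Z$ with mean square error at most $1-\varrho^2(1-4/d)$. The Gaussian maximum-entropy bound then gives eq. (25).

A nonnegative quadratic form in centered Gaussian variables has a second moment of at most three times its squared mean. Thus $\chi_{\rm obs}$ has mean $\chi_\sigma$ and variance at most $3(\langle\hat Q\rangle^2+\langle\hat P\rangle^2)/(n\gamma)$. Also $k=n\gamma_K+O(\sqrt n)$, and Slepian–Wolf coding achieves

$${\rm leak}=k[\ln d-I(X;Z)]+O(\sqrt n).$$

Choose $t=n^{-1/2}$. Except with any fixed small probability, eq. (22) then gives

$$\frac{\ell\ln2}{n}\ge\gamma_K\big[I(X;Z)-\chi_\sigma\big]-O(n^{-1/2}).\tag{26}$$

Taking $d$ large and $\gamma$ small, *every rate below $I-\chi_\sigma$ is achieved against general attacks*.

The constants are small enough for realistic blocks. The table gives four substitutions into eqs. (22) and (23), evaluated by hand. All use $\xi=0.01$, $d=256$, $\epsilon+\epsilon_{\rm cor}=10^{-10}$ split equally, and $k=n\gamma_K$. We assume ${\rm leak}=k(\ln d-\beta I)$, with efficiencies $\beta$ that eq. (25) permits. The margin $\chi_{\rm obs}-\chi_\sigma$ is at least five standard deviations. Information quantities are in nats except in the last row.

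| | A | B | C | D |
|---|---|---|---|---|
| Squeezing | 1.76 dB | 10 dB | 10 dB | none (coherent) |
| $a$ | 0.75 | 5 | 5 | 2.5 |
| Loss | 10 dB | 2 dB | 10 dB | 10 dB |
| $n$ | $10^9$ | $10^8$ | $10^{11}$ | $10^9$ |
| $\gamma$ | 1/16 | 1/100 | 1/400 | 1/10 |
| $\gamma_K$ | 0.5 | 0.8 | 0.9 | 0.8 |
| $\beta$ | 0.95 | 0.90 | 0.95 | 0.95 |
| $10^5\,t$ | 7 | 70 | 4 | 5 |
| $I$ | 0.0413 | 1.3622 | 0.3678 | 0.1681 |
| $\chi_\sigma$ | 0.0135 | 0.5817 | 0.2796 | 0.1333 |
| $h$ | 3.776 | 1.934 | 3.480 | 3.880 |
| $\mu$ | 0 | 0 | 0 | 0.151 |
| Bound (7) on $\kappa$ | 22.63 | 9.62 | 21.21 | 21.35 |
| Margin | 0.003 | 0.016 | 0.0015 | 0.0025 |
| $\chi^*+\delta$ | 0.0275 | 0.6650 | 0.2862 | 0.1446 |
| **Key bits per signal, at least** | **0.008** | **0.64** | **0.082** | **0.017** |

Case A uses less squeezing than the threshold of [1]. Its loss is beyond the reach of the uncertainty-relation proofs at any block length.

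Case B has the channel, block length and security parameter at which [12] obtains 0.222 bits per signal with coherent states and heterodyne detection. Our higher rate is the benefit of squeezing, which the theorem now lets us certify.

Case C exceeds the heterodyne protocol's ideal asymptotic rate at the same loss. With no excess noise, perfect reconciliation and large modulation, that rate is $-\eta^{-1}\log_2(1-\eta)-\log_2e$ [7], or 0.077 bits.

Case D is the coherent-state homodyne protocol of [6], with a biased basis choice.

## VI. Losses and other imperfections

Consider squeezed states on a pure-loss channel with $0<\eta<1$. Put

$$V=\tilde\Delta^{-2}>1,\qquad V_B=\eta V+1-\eta,\qquad V_E=(1-\eta)V+\eta .$$

Eq. (1) gives $\nu_1=V_E/2$, $\nu_2=\frac12$ and $4\nu_3^2=VV_E/V_B$. Therefore

$$I=\ln\frac V{V_E}+\ln\frac{\nu_1}{\nu_3},\qquad
\frac{\nu_1^2}{\nu_3^2}=1+\eta(1-\eta)\frac{(V-1)^2}V,\qquad
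4\nu_3^2-1=\frac{(1-\eta)(V^2-1)}{V_B}.$$

The function $\nu g'(\nu)=1+\sum_{j\ge1}(2\nu)^{-2j}/(2j+1)$ is decreasing, and exceeds one by at most $1/[3(4\nu^2-1)]$. Using this in $\chi=\int_{\nu_3}^{\nu_1}g'(\nu)\,d\nu$, we find

$$I-\chi\ge-\ln\big[1-\eta(1-\tilde\Delta^2)\big]-\frac{V_B}{6(1-\eta)(V^2-1)}\ln\Big[1+\eta(1-\eta)\frac{(V-1)^2}V\Big].\tag{27}$$

The last term is at most $\eta(1-\tilde\Delta^2)/6$ in magnitude, and it vanishes as $V\to\infty$.

The pure-loss state does not have full rank, so we use a reference with a little excess noise. Since $\mathsf Q,\mathsf P\ge0$, the actual mean of $\chi_{\rm obs}$ is then at most $\chi_\sigma$. Moreover $\chi_\sigma\to\chi$ as the reference noise vanishes. Eq. (26) now has two consequences.

First, *for any squeezing and any loss, every rate below $\frac56\eta(1-\tilde\Delta^2)$ nats per signal is achieved.* By continuity, the rate remains positive under sufficiently small excess noise.

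Second, *every rate below $-\log_2(1-\eta)$ bits per signal is achieved with finite squeezing*, with a finite-size correction of order $n^{-1/2}$. No point-to-point protocol can exceed this limit [15].

Several imperfections are already covered. The theorem holds for every joint state, so impure squeezing, detector inefficiency and electronic noise may be attributed to Eve. An entangled source may even be under her control.

Finite range and resolution are handled in step 4. A range of $2\sqrt{\ln n}$ standard deviations keeps the honest saturation probability below $4/n$. A finite cell width raises the mean score by an amount of the order of that width. If Bob's key intervals have unequal reference probabilities $r_z$, then eq. (5) holds after $h$ is lowered by $\ln(d\max_zr_z)$.

Sections III and IV use only eq. (5) and the form of eq. (4), which allows two further variants.

- In the coherent-state protocol, both bases can contribute key. Include Bob's uniformly random basis in $Z$, and average $\hat\chi$ over the two bases. Announcing the basis adds $\ln2$ per round to the leak, which cancels the increase in $\ln d$.
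- Bob can add Gaussian noise of variance $v'$ before binning, which improves the noise tolerance [23]. Repeat the derivation of eq. (6) with Kraus operators proportional to $e^{-(y-q_B)^2/4v'}$, so that $\rho_y$ and $\sigma_y$ are two-mode states. Each $\sigma_y$ is a full-rank Gaussian with mean linear in $y$, fixed covariance and no $q$–$p$ correlations. The right side of eq. (6) is therefore again a form in the positions, plus a form in the momenta, plus a constant.

## VII. Conclusions

The squeezing threshold and the loss ceilings in earlier finite-key proofs for homodyne detection are not properties of the signals or the detectors. The ordinary second moments of the test data certify the Gaussian rate against all attacks. Two inequalities make this possible. Eq. (12) turns Gaussian extremality into a Rényi bound with a bounded operator, and eq. (18) relates that operator to separate tests of $q$ and $p$.

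Some idealizations remain. The prepare-and-measure versions assume exact Gaussian modulation, and we have not bounded the effect of a finite constellation. Both parties' quadrature measurements and phase references are trusted, whereas the uncertainty-relation proofs need to trust only one side. Finally, our test rounds produce no key. The heterodyne analysis of [12] avoids that sacrifice by testing after reconciliation, and doing the same for homodyne data would improve the rates for short blocks.
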